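\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[left=3cm,top=3.8cm,right=3cm]{geometry}
\addtocontents{toc}{\protect\setcounter{tocdepth}{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Intersections of thin Cantor sets in two bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain intersection theorems for explicit Cantor sets of arbitrarily small thickness. Fix $\kappa\in(0,1)$ and let $C_g$ consist of the numbers in $[0,1]$ whose base $g$ digits are all less than $\kappa g$. For large coprime $p<q\le p^{\log p}$ satisfying a finite condition, which holds for almost all such pairs, we show that $C_p-C_q$ is the closure of its interior, and that on a dense open set of translations $C_p\cap(C_q+z)$ has nearly the dimension given by the co-dimension formula. As an application, infinitely many integers have all their digits less than $\kappa p$ in base $p$ and less than $\kappa q$ in base $q$. For these pairs of bases this proves a conjecture of Bloom and Croot. The proof replaces Schmidt's game by random strategies, which are steered through resonances using linear forms in logarithms.
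\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

The co-dimension formula predicts that subsets of the line of dimensions $s_1$ and $s_2$ meet in a set of dimension $s_1+s_2-1$. Results in this direction usually concern typical positions or generic sets, see \cite{Mat,MY,SS}, and do not decide whether two given sets meet.

The standard tool for given sets is Newhouse's thickness \cite{New}, which compares each gap of a compact set with the pieces of the set on either side of it. By the gap lemma, two interleaved Cantor sets meet if the product of their thicknesses exceeds $1$. Falconer and Yavicoli \cite{FY}, using a form of the potential game of \cite{BFS}, bounded from below the dimension of the intersection of several compact sets in $\R^d$ of large thickness. In this paper we study sets whose thickness is as small as we please.

For $\kappa\in(0,1)$ and an integer $g>1/\kappa$ let
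\[
C_g:=\Big\{\sum_{i\ge1}d_ig^{-i}:\ d_i\in\Z,\ 0\le d_i<\kappa g\Big\}.
\]
This set has dimension $\log\lceil\kappa g\rceil/\log g$, diameter $\lambda_g:=(\lceil\kappa g\rceil-1)/(g-1)$ and thickness $\lambda_g/(1-\lambda_g)$. For large $g$ the dimension is close to $1$ and the thickness is close to $\kappa/(1-\kappa)$. The product of the thicknesses of $C_p$ and $C_q$ is at least $1$ exactly when
\begin{equation}\label{egrs}
\lambda_p+\lambda_q\ge1,
\end{equation}
and this fails for all large bases if $\kappa<1/2$.

The same threshold occurs in number theory. Erd\H{o}s, Graham, Ruzsa and Straus \cite{EGRS} proved that under \eqref{egrs} infinitely many integers have all their base $p$ digits less than $\kappa p$ and all their base $q$ digits less than $\kappa q$. It follows that $\binom{2n}{n}$ is infinitely often coprime to any two given odd primes. Bloom and Croot \cite[Conjecture 1]{BC} conjectured that, for any number of pairwise multiplicatively independent bases, such integers are infinite in number as soon as the co-dimensions of the corresponding Cantor sets add up to less than $1$. They point out that this would be of interest even for two bases. Improving on \cite{CMS}, they showed for large bases that infinitely many $n$ have at most $\eps\log n$ digits that are too large. We remove all the exceptional digits for two large bases, for every $\kappa$, under the following condition.

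\begin{definition}\label{adm}
Coprime integers $p<q\le p^{\log p}$ form a {\em $B$-admissible pair} if
\begin{equation}\label{D}
|p^aq^{-b}-1|>p^{-1/20}\quad\text{for all integers $a,b$ with }1\le b\le(\log p)^B.
\end{equation}
\end{definition}

This is a finite condition, and it rarely fails. Fix $B$, a large $p$, and $Q\ge p$. For each $b$ only $O(b)$ values of $a$ matter when $q\in[Q,2Q]$, and each excludes an interval of length $O(Qp^{-1/20})$. So \eqref{D} fails for at most $Qp^{-1/21}$ integers $q\in[Q,2Q]$. In particular it holds for almost all primes $q$ in any such range below $p^{\log p}$.

We now state our main results.

\begin{theorem}[Intersection of thin Cantor sets]\label{TCantor}
Given $\kappa,\eps\in(0,1)$ there are $B$ and $p_0$ such that the following holds for every $B$-admissible pair with $p\ge p_0$. There is an open set $U\subset\R$, contained and dense in $C_p-C_q$, such that for every $z\in U$
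\[
\dim_H\big(C_p\cap(C_q+z)\big)\ \ge\ \dim_HC_p+\dim_HC_q-1-\frac{\eps}{\log p}\ >\ 0 .
\]
In particular $C_p-C_q$ and $C_p+C_q$ are the closures of their interiors.
\end{theorem}

\begin{theorem}[Small digits in two bases]\label{TInt}
Under the same hypotheses, for all large $X$ there are at least
\[
X^{\dim_HC_p+\dim_HC_q-1-\eps/\log p}
\]
positive integers $n\le X$ all of whose base $p$ digits are less than $\kappa p$ and all of whose base $q$ digits are less than $\kappa q$.
\end{theorem}

By the theorem of Shmerkin \cite{Sh} and Wu \cite{Wu}, the dimension in Theorem \ref{TCantor} is at most $\dim_HC_p+\dim_HC_q-1$ for every $z$. So the bound is sharp up to the term $\eps/\log p$, which is an arbitrarily small fraction of the co-dimension. Theorem \ref{TInt} extends the result on binomial coefficients, which is the case $k=2$ below.

\begin{corollary}\label{multi}
For each $k\ge2$ there are $B$ and $p_0$ such that, for every $B$-admissible pair of primes with $p\ge p_0$, the multinomial coefficient $(kn)!/(n!)^k$ is coprime to $pq$ for infinitely many $n$.
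\end{corollary}

No criterion that is invariant under scaling, such as one in terms of dimension or thickness, could give Theorem \ref{TCantor}. The obstruction is similar to that in \cite{NPS}.

\begin{observation}\label{scaling}
If $\lambda_p+\lambda_q<1$ then $C_p-\theta C_q$ has empty interior for a residual set of $\theta>0$. Indeed, let $\delta=(1-\lambda_p-\lambda_q)/3$. If $|\theta p^a-q^b|<\delta$ with $a,b\ge1$, then $p^a(C_p-\theta C_q)\subset\Z+[-\lambda_q-\delta,\lambda_p+\delta]$, so $C_p-\theta C_q$ contains no interval of length $p^{-a}$. The ratios $q^b/p^a$ are dense in $(0,\infty)$, so for a residual set of $\theta$ this happens with arbitrarily large $a$.
\end{observation}

Our results fall short of the full conjecture of Bloom and Croot in three ways: there are only two bases, they are large in terms of $\kappa$, and pairs that fail \eqref{D} are not covered.

As in \cite{CMS,BC}, we choose digits in blocks, from the most significant downwards, and use Fourier analysis. The difficulty is resonance. When $p^a$ is very close to $q^b$, the two digits at that scale are locked together, and whether both can be small was decided by digits chosen much earlier. Resonances of every strength occur, and several may depend on the same earlier digits. We therefore choose the digits at random, and condition the earlier choices on success at each resonance. The main point, Proposition \ref{steer}, is that conditioning preserves a Fourier decay estimate with a loss that is summable over all levels.

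The induction on scales is modelled on multiscale analysis \cite{FS}. Strong resonances are far apart by Baker's theorem, which we apply at a gap between digits as Stewart did in \cite{St}. Section \ref{SRes} contains these arithmetic facts. Strategies are introduced in Section \ref{SStrat} and constructed in Section \ref{SCon}, and the theorems follow in Sections \ref{SDim} and \ref{SApp}. Some Fourier estimates are proved in the Appendix.

\section{Resonances between two bases}\label{SRes}

We fix $\kappa$ and $\eps$. Constants $C,C_1,\dots$ depend only on these unless stated otherwise. The pair $p,q$ is $B$-admissible for a number $B$ chosen in Section \ref{SCon}, and $p$ is large in terms of $\kappa$, $\eps$ and $B$. We write $\Lambda=\log p$ and $e(x)=\exp(2\pi ix)$.

A {\em position} is a pair $j=(g,a)$ with $g\in\{p,q\}$ and $a\in\Z$. Its {\em time} is $t(j)=a\log g$. A {\em cut} is a real number at distance at least $\Lambda/10$ from every $t(j)$. Every interval of length $\Lambda$ contains a cut. Two positions whose times differ by less than $\Lambda/10$ form a {\em couple}. Each position lies in at most one couple. Couples, and positions that lie in no couple, are called {\em groups}.

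Let $\Gamma=\Z[1/p]\times\Z[1/q]$, and put $\xi_j=(p^{-a},0)$ for $j=(p,a)$ and $\xi_j=(0,q^{-a})$ for $j=(q,a)$. For $\zeta=(\zeta_1,\zeta_2)\in\Gamma$ let
\[
\bar\zeta=\zeta_1+\zeta_2,\qquad\|\zeta\|=\max(|\zeta_1|,|\zeta_2|).
\]
With $\sigma(k)=\log_2(1+|k|)$, we measure the complexity of $\zeta$ by
\[
N_s(\zeta)=\min\Big\{\sum_j\sigma(k_j):\ \zeta=\sum_{t(j)>s}k_j\xi_j,\ k_j\in\Z\Big\},\qquad N=N_{-\infty}.
\]
The function $N_s$ is subadditive, increases with $s$, and is at least $1$ on non-zero vectors. Also
\begin{equation}\label{size}
\|\zeta\|\le2^{N_s(\zeta)}e^{-s}.
\end{equation}
For a cut $t$ let $\Gamma_t$ be the group generated by the $\xi_j$ with $t(j)<t$. It is a rectangular lattice with both spacings at least $p^{1/10}e^{-t}$, so
\begin{equation}\label{lattice}
\sum_{0\ne m\in\Gamma_t}(e^t\|m\|)^{-n}\le Cp^{-n/10}\qquad(9\le n\le10).
\end{equation}

A resonance is a vector of low complexity for which $\bar\zeta$ is much smaller than $\|\zeta\|$. We record where the strong ones begin.

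\begin{definition}
For $H,F\ge2$, $\Sigma(H,F)$ is the set of $b\in\R$ for which some $\zeta\in\Gamma$ satisfies
\[
N(\zeta)\le H,\qquad e^{-b}\le\|\zeta\|\le e^{H-b},\qquad|\bar\zeta|\le e^{-b-F}.
\]
\end{definition}

We use Baker's theorem in the following form \cite{BW}. There is an absolute constant $C$ such that, if $r>0$ is rational with numerator and denominator at most $e^h$, where $h\ge1$, and $rp^aq^{a'}\ne1$, then
\begin{equation}\label{baker}
|rp^aq^{a'}-1|\ge\exp\big(-Ch\log p\,\log q\,\log(3+|a|+|a'|)\big).
\end{equation}

\begin{lemma}\label{sep}
There is an absolute constant $C_0\ge1$ with the following property. Suppose that $S\ge H+1$ and $F\ge\big(C_0H(\log q)^2\log S\big)^{2H+2}$. Then any two points of $\Sigma(H,F)$ at distance at most $S$ are at distance at most $(H\log q)^{C_0H}$.
\end{lemma}

\begin{proof}
Let $\zeta,\zeta'$ correspond to the two points. Then $\Delta:=\big|\log\|\zeta\|-\log\|\zeta'\|\big|$ differs from their distance by at most $H$. Put $R=C'H(\log q)^2\log(\Delta+3)$, with $C'$ a large absolute constant. If $C_0$ is large then $F\ge R^{2H+2}$. Since $|\bar\zeta|\le e^{-F}\|\zeta\|$, and likewise for $\zeta'$,
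\[
\frac{\zeta_1\zeta_2'}{\zeta_2\zeta_1'}=1+O(e^{-F}).
\]
Each of these four coordinates $Y$ is a sum of terms $kg^{-a}$ with $|k|\le2^H$, and there are at most $2H$ terms altogether. Call $\log(|Y|g^a)$ the depth of such a term. One of the intervals $(R^i,R^{i+1}]$ with $1\le i\le2H+1$ contains no depth; call it $(d,Rd]$. Let $a(Y)$ be the largest integer with $|Y|g^{a(Y)}\le e^d$. Discarding the terms of depth greater than $Rd$ gives
\[
Y=Mg^{-a(Y)}\big(1+O(H2^He^{-Rd})\big),\qquad M\in\Z,\quad0<|M|\le2e^d.
\]
Hence $|rp^aq^{a'}-1|\le e^{-Rd/2}$, where $r>0$ is rational with numerator and denominator at most $4e^{2d}$, and
\[
|a|\log p=\Delta+O(\log p),\qquad|a'|\log q=\Delta+O(\log q).
\]
For large $C'$, \eqref{baker} forces $rp^aq^{a'}=1$. As $p$ and $q$ are coprime, $p^{|a|}\le4e^{2d}$, so $\Delta\le R^{2H+2}$. Taking logarithms gives $\log(\Delta+3)=O(H\log(H\log q))$.
\end{proof}

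At scales too small for Lemma \ref{sep} we use admissibility instead. A couple $\{j,j'\}$, with $j$ in base $p$, is {\em resonant} for a non-zero $(m,m')\in\Z^2$ if
\[
|me^{-t(j)}+m'e^{-t(j')}|\le p^{-1/15}\min(e^{-t(j)},e^{-t(j')}).
\]

\begin{observation}\label{once}
An interval of length $\Lambda^B$ contains at most one couple that is resonant for a given vector. For each such couple $e^{t(j')-t(j)}$ equals $-m'/m$ up to a relative error $p^{-1/15}$. Two of them would give $|p^aq^{-b}-1|\le3p^{-1/15}$ with $1\le b\le\Lambda^B$, contrary to \eqref{D}.
\end{observation}

\begin{lemma}\label{calm}
Fix $H\ge2$ and $B\ge3$, and let $F=\Lambda^{B-2}$. If $p$ is large, every interval of length $\Lambda^{B-1}$ contains a cut $t$ for which no $\zeta\in\Gamma$ satisfies
\begin{equation}\label{clean1}
N(\zeta)\le H,\qquad p^{1/10}e^{-t}\le\|\zeta\|\le e^{2F-t},\qquad|\bar\zeta|\le2e^{H-t}.
\end{equation}
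\end{lemma}

\begin{proof}
Here constants may depend on $H$. Suppose that $\zeta$ satisfies \eqref{clean1}, and let $j$ be the earliest position used in a representation realising $N(\zeta)$. The coefficients are at most $2^H$, so $\|\zeta\|$ is comparable to $e^{-t(j)}$, and $|t-t(j)|\le3F$. Both $\bar\zeta$ and the contribution to it of the later groups are $O(p^{-1/10}e^{-t(j)})$. So the group of $j$ is a couple that is resonant for a vector with entries at most $2^H$. By Observation \ref{once}, only $O(1)$ such couples lie within $3F$ of the given interval. They exclude $O(1)$ intervals of length $6F$, and what is left contains a cut.
\end{proof}

\section{Strategies}\label{SStrat}

\subsection*{Definition of a strategy}
Let $\Omega$ be the compact dual of the discrete group $\Gamma$, with characters $e_\zeta$, $\zeta\in\Gamma$. Each $(x_1,x_2)\in\R^2$ defines a point $[x_1,x_2]\in\Omega$ at which $e_\zeta=e(\zeta_1x_1+\zeta_2x_2)$. For $y\in\R$ we write $\omega+y$ for $\omega+[y,y]$. The {\em phase} $\omega_j\in[0,1)$ is given by $e(\omega_j)=e_{\xi_j}(\omega)$. If $\omega=[x_1,x_2]$ and $j=(p,a)$, then $\omega_j$ is the fractional part of $x_1/p^a$. So $\omega_j<\kappa$ implies that the digit of $x_1$ of weight $p^{a-1}$ is less than $\kappa p$. The same holds for $x_2$ in base $q$.

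Fix a smooth probability density $\phi\le(1+\eps)/\kappa$ with compact support in $(0,\kappa)$. Choose $c_0\in(0,1)$ with $|\wh\phi(k)|\le e^{-3c_0\sigma(k)}$ for all $k\in\Z$. Let $\phi_g$ be the convolution of $\phi$ with the uniform density on $[-\frac1{2g},\frac1{2g}]$, regarded as a function on $\R/\Z$. Fix also a smooth even probability density $w$ supported in $[-1,1]$. For cuts $s,t$ with $t-s\ge\Lambda$ put
\[
\Psi_{s,t}(\omega)=\prod_{\substack{j=(g,a)\\ s<t(j)<t}}\phi_g(\omega_j),\qquad
S_{s,t}f(\omega)=\int(\Psi_{s,t}f)(\omega+y)\,e^{-t}w(e^{-t}y)\,dy .
\]

\begin{definition}
A {\em strategy} on $(s,t]$ is an operator
\[
T=G_nS_{t_{n-1},t_n}\cdots G_1S_{t_0,t_1}\qquad\text{with }\ T1=1,
\]
where $s=t_0<\dots<t_n=t$ are cuts with $t_i-t_{i-1}\ge\Lambda$, and each $G_i$ is multiplication by a continuous function with values in $(0,1+\eps]$.
\end{definition}

We may write $Tf(\omega)=\int f(\omega+y)\,d\nu_\omega(y)$, where $\nu_\omega$ is the law of a sum $y_n+\dots+y_1$ of successive random moves with $|y_i|\le e^{t_i}$. Put
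\[
\alpha=\frac{\log(1/\kappa)}{\log p}+\frac{\log(1/\kappa)}{\log q}+\frac{3\eps}{\log p}.
\]

\begin{proposition}\label{does}
The probability measure $\nu_\omega$ is supported in $[-2e^t,2e^t]$ and has density at most $Ce^{\alpha(t-s)-t}$. If $y$ is in its support and $|y'|\le2e^s$, then $(\omega+y+y')_j\in(0,\kappa)$ whenever $s<t(j)<t$.
\end{proposition}

\begin{proof}
The product of all the factors $\phi_g$ and $G_i$ is at most $Ce^{\alpha(t-s)}$, and the convolution of the scaled copies of $w$ is at most $Ce^{-t}$. If $t_{i-1}<t(j)<t_i$, then after the move $y_i$ the phase at $j$ lies in the support of $\phi_g$. The later moves and $y'$ total at most $4e^{t_{i-1}}$, so they change this phase by at most $4p^{-1/10}$.
\end{proof}

For $\eta\in\R$ let $T^\eta f(\omega)=\int e(\eta y)f(\omega+y)\,d\nu_\omega(y)$, and define $S^\eta_{s,t}$ in the same way. Then
\begin{equation}\label{twist}
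T^\eta e_\zeta=e_\zeta\,T^{\eta+\bar\zeta}1,\qquad
S_{s,t}^\eta1=\sum_\zeta\wh\Psi_{s,t}(\zeta)\,\wh w\big(e^t(\eta+\bar\zeta)\big)\,e_\zeta .
\end{equation}
Set $\gamma=(1-e^{-c_0})/4$ and $\beta=\gamma/60$, and define
\begin{gather*}
W_{c,s}(\zeta)=e^{cN_s(\zeta)}(1+e^s\|\zeta\|)^{10},\qquad v_t(\eta)=\min\big(1,(e^t|\eta|)^{1/2}\big),\qquad V_t=1-\gamma v_t,\\
\|f\|_{c,s}=\sum_\zeta|\wh f(\zeta)|W_{c,s}(\zeta),\qquad
\|f\|_{c,s}^{t,\eta}=\sum_\zeta|\wh f(\zeta)|W_{c,s}(\zeta)V_t(\eta+\bar\zeta).
\end{gather*}
The weight $W_{c,s}$ is submultiplicative, so $\|\cdot\|_{c,s}$ is a Banach algebra norm. The second norm lies between $\frac34\|\cdot\|_{c,s}$ and $\|\cdot\|_{c,s}$.

\begin{definition}
A strategy $T$ on $(s,t]$ is {\em $c$-good} if
\begin{equation}\label{good}
\|T^\eta1\|_{c,s}^{t,\eta}\le V_s(\eta)\qquad\text{for all }\eta\in\R.
\end{equation}
\end{definition}

Informally, a frequency $\eta$ survives a good strategy only if it is nearly cancelled by some $\bar\zeta$, and it then loses a factor $e^{-cN_s(\zeta)}$. The function $V$ pays for small errors at scales where $\eta$ is too small to be felt.

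\subsection*{Good properties of strategies}

\begin{proposition}\label{props}
Let $T$ be a strategy on $(s,t]$.
\begin{enumerate}[(i)]
\item If $T$ is $c$-good then it is $c'$-good for $0<c'\le c$. If also $T'$ is a $c$-good strategy on $(t,\tau]$, then $T'T$ is a $c$-good strategy on $(s,\tau]$.
\item If $\|T^\eta1\|_{c,s}\le2$ for all $\eta$, then \eqref{good} holds whenever $v_t(\eta)\le\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from \eqref{twist} and $W_{c,s}(\zeta+\zeta')\le W_{c,s}(\zeta)W_{c,t}(\zeta')$.

For (ii), let $(\theta_\zeta)$ be finitely supported with $|\theta_\zeta|\le W_{c,s}(\zeta)$. The function $\eta\mapsto\sum\theta_\zeta\wh{T^\eta1}(\zeta)$ is bounded by $2$, and is the Fourier transform of a measure on $[-2e^t,2e^t]$. By Bernstein's inequality its derivative is at most $8\pi e^t$. Hence $\|T^\eta1-1\|_{c,s}\le8\pi e^t|\eta|$. With $v=v_t(\eta)\le\beta$, the left side of \eqref{good} is therefore at most $1-\gamma v+8\pi v^2\le1-\gamma v/2\le V_s(\eta)$.
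\end{proof}

We also note that, for $t-s\ge\Lambda$,
\begin{equation}\label{slack}
|\wh w(e^t\eta)|\,V_t(\eta)\le V_s(\eta)-\tfrac12\gamma v_t(\eta).
\end{equation}
Indeed, if $e^t|\eta|\le p^{1/2}$ then $v_s(\eta)\le v_t(\eta)/2$, and otherwise $|\wh w(e^t\eta)|\le1/2$.

Call a cut $t$ {\em $u$-quiet} if, for every cut $s\le t-\Lambda$,
\begin{equation}\label{quiet}
\sum_{0<e^t\|\zeta\|\le e^u}|\wh\Psi_{s,t}(\zeta)|\,W_{c_0,s}(\zeta)\,(1+e^t\|\zeta\|)^{1/2}\,|\wh w(e^t\bar\zeta)|\le p^{-1/5}.
\end{equation}
The next lemma is proved in the Appendix.

\begin{lemma}\label{fourier}
Let $s,t$ be cuts with $t-s\ge\Lambda$, and let $\Psi=\Psi_{s,t}$.
\begin{enumerate}[(a)]
\item $\wh\Psi$ is supported on $\Gamma_t$, $\wh\Psi(0)=1$, and $|\wh\Psi(\zeta)|W_{c_0,s}(\zeta)\le e^{-c_0}$ for $\zeta\ne0$. Moreover $\|\Psi\|_{c_0,s}\le e^{t-s}$.
\item There is $C_1\ge1$, independent of $B$, such that if $t-s\le\Lambda^B$ then, for all $\eta$,
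\[
\sum_\zeta|\wh{S^\eta_{s,t}1}(\zeta)|\,W_{c_0,s}(\zeta)\,(1+e^t|\eta+\bar\zeta|)^2\le C_1 .
\]
\item If $e^u<p^{1/10}$ then every cut is $u$-quiet. Otherwise every interval of length $\exp(e^{2u})$ contains a $u$-quiet cut.
\end{enumerate}
\end{lemma}

\subsection*{Strategies away from resonances}

\begin{proposition}\label{regular}
There is $H_1\ge2$, depending only on $\kappa$ and $\eps$, with the following property. Let $s,t$ be cuts with $\Lambda\le t-s\le\Lambda^B$. Suppose that no non-zero $\zeta\in\Gamma_t$ has $N_s(\zeta)\le H_1$ and $|\bar\zeta|\le2e^{H_1-t}$. Then $Z=S_{s,t}1$ satisfies $|Z^{-1}-1|\le\eps/3$, the operator $R=Z^{-1}S_{s,t}$ is a $\frac{c_0}2$-good strategy, and for all $\eta$
\begin{equation}\label{tail}
\sum_\zeta|\wh{R^\eta1}(\zeta)|\,W_{c_0/2,s}(\zeta)\,(1+e^t|\eta+\bar\zeta|)\le2C_1 .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\eta$, and call $\zeta\in\Gamma_t$ light if $N_s(\zeta)\le H_1/2$ and $e^t|\eta+\bar\zeta|\le e^{H_1}$. By hypothesis at most one $\zeta$ is light. By Lemma \ref{fourier}(b), the other terms of $S^\eta_{s,t}1$ have total size at most $\delta_0:=C_1(e^{-c_0H_1/4}+e^{-H_1})$ in the norm appearing in \eqref{tail}. We take $H_1$ so large that $\delta_0\le\eps\gamma\beta/10$.

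For $\eta=0$ the light vector is $0$. So $Z-1$ has norm at most $\delta_0$, and $Z^{-1}-1$ has norm at most $2\delta_0$, for the submultiplicative weight $W_{c_0/2,s}(\zeta)(1+e^t|\bar\zeta|)$. This gives the bound for $Z^{-1}$ and \eqref{tail}. Together with Lemma \ref{fourier}(a) it also gives
\[
\|R^\eta1\|_{c_0/2,s}^{t,\eta}\le\max\big(e^{-c_0},\ |\wh w(e^t\eta)|V_t(\eta)\big)+5\delta_0 .
\]
If $v_t(\eta)>\beta$ this is at most $V_s(\eta)$, by \eqref{slack} and since $e^{-c_0}=1-4\gamma$. Proposition \ref{props}(ii) covers the remaining $\eta$.
\end{proof}

We call such an $R$ a {\em regular step}. A $c$-good strategy {\em ends with a regular step} if it is one, or if it has the form $RT$ with $R$ a regular step and $T$ a $c$-good strategy.

\subsection*{Steering through a resonance}

We now come to the key step. The interval $(s,t]$ below may contain resonances, so $S_{s,t}1$ may vanish. We show that a long good strategy above it can be conditioned on passing through it, at a small cost in the exponent.

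\begin{proposition}\label{steer}
There is $\theta>0$, depending only on $\kappa$ and $\eps$, with the following property. Let $s<t<\tau$ be cuts, where $t$ is $u$-quiet and $t-s\ge\max(\Lambda,u)$. Let $0<c'<c\le c_0/2$, and let $T'$ be a $c$-good strategy on $(t,\tau]$ that ends with a regular step. Let $H\ge2$, and let $D\le t-s$ satisfy $\|S_{s,t}^\eta1\|_{c_0,s}\le e^D$ for all $\eta$. Suppose that:
\begin{enumerate}[(i)]
\item no $\zeta\in\Gamma$ has $N_s(\zeta)\le H$, $\|\zeta\|\ge e^{-t}$ and $|\bar\zeta|\le2e^{H-\tau}$;
\item $\delta:=e^{-u/2}+e^{D-(c-c')H/2}\le\theta(c-c')$.
\end{enumerate}
Then there is a $c'$-good strategy on $(s,\tau]$.
\end{proposition}

\begin{proof}
Write $S=S_{s,t}$, $\Psi=\Psi_{s,t}$, $W=W_{c_0,s}$ and $|m|=e^t\|m\|$. Given $\eta$, write $x=e^t\eta$ and $v=v_t(\eta)$.

\smallskip
{\em Step 1: removing the small vectors.} Let $Z_0$ be the part of the Fourier series of $S1$ with $|\zeta|\le e^u$. It is real. By \eqref{quiet}, $G:=1/Z_0$ is within $2p^{-1/5}$ of $1$ in the Banach algebra with weight $W(\zeta)(1+|\zeta|)^{1/2}$. Put $f_\eta=G\,S^\eta1$. Its spectrum lies in $\Gamma_t$, and $\|f_\eta\|_{c_0,s}\le2e^D$. By Lemma \ref{fourier}(a),
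\begin{equation}\label{f1}
|\wh f_\eta(0)|\le2,\qquad|\wh f_\eta(m)|W(m)\le e^{-c_0}+2p^{-1/5}\quad(m\ne0).
\end{equation}
Next, $f_0-1=G(S1-Z_0)$, and every $\zeta$ in the spectrum of $S1-Z_0$ satisfies $e^u<(1+|m|)(1+|m-\zeta|)$ for all $m$. Hence
\begin{equation}\label{f2}
|\wh{(f_0-1)}(m)|\,W(m)\le2e^{-u/2}(1+|m|)^{1/2}\qquad\text{for all }m.
\end{equation}
Finally, $f_\eta-\wh w(x)f_0=GE$, where
\[
\wh E(\zeta)=\wh\Psi(\zeta)\big(\wh w(x+e^t\bar\zeta)-\wh w(x)\wh w(e^t\bar\zeta)\big).
\]
Here $\wh E(0)=0$ and $|\wh E(\zeta)|\le Cv|\wh\Psi(\zeta)|$. Therefore
\begin{equation}\label{f3}
|\wh{GE}(0)|\le Cp^{-1/5}v,\qquad|\wh{GE}(m)|W(m)\le Cv\quad\text{for all }m.
\end{equation}

\smallskip
{\em Step 2: only one vector matters.} By \eqref{twist},
\[
T'^{\,\eta}f_\eta=\sum_{m\in\Gamma_t}\sum_{\zeta\in\Gamma}\wh f_\eta(m)\,a(m,\zeta)\,e_{m+\zeta},\qquad a(m,\zeta):=\wh{T'^{\,\eta+\bar m}1}(\zeta).
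\]
Since $T'$ is $c$-good and ends with a regular step, \eqref{tail} gives, for each $m$,
\begin{equation}\label{amass}
\sum_\zeta|a(m,\zeta)|\,W_{c,t}(\zeta)\,(1+e^\tau|\eta+\bar m+\bar\zeta|)\le C.
\end{equation}
Call $(m,\zeta)\in\Gamma_t\times\Gamma$ light if
\[
N_s(m)+N_t(\zeta)\le H/2\qquad\text{and}\qquad e^\tau|\eta+\bar m+\bar\zeta|\le e^H.
\]
By \eqref{amass}, the terms that are not light have total $\|\cdot\|_{c',s}$-norm at most $Ce^D(e^{-(c-c')H/2}+e^{-H})\le C\delta$.

By (i), the vectors $m+\zeta$ of any two light pairs are within $e^{-t}$ of each other. Let $z$ be one of these vectors, and let $m_*$ be a point of $\Gamma_t$ nearest to $z$. If $(0,0)$ is light, or if there are no light pairs, we take $z=m_*=0$. For a light pair with $m\ne m_*$,
\[
\|\zeta\|\ge\|m-z\|-e^{-t}\ge\tfrac12\|m-m_*\|-e^{-t}\ge\tfrac13\|m-m_*\|,
\]
and so
\[
W_{c',s}(\zeta)\le W_{c,t}(\zeta)\Big(\frac{1+e^s\|\zeta\|}{1+e^t\|\zeta\|}\Big)^{10}\le C\,W_{c,t}(\zeta)\big(|m-m_*|^{-10}+e^{10(s-t)}\big).
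\]
Since $e^{10(s-t)}e^D\le e^{-u}$, we conclude that
\begin{equation}\label{one}
\big\|T'^{\,\eta}f_\eta-\wh f_\eta(m_*)\,e_{m_*}T'^{\,\eta+\bar m_*}1\big\|_{c',s}\le C\sum_{m\ne m_*}\frac{|\wh f_\eta(m)|W(m)}{|m-m_*|^{10}}+C\delta .
\end{equation}
By \eqref{lattice} and \eqref{f1}, the right side is always at most $C/p+C\delta$. If $m_*=0$ it is at most $Cv/p+C\delta$, by \eqref{f2} and \eqref{f3}.

\smallskip
{\em Step 3: normalisation.} For $\eta=0$ the pair $(0,0)$ is light and $T'1=1$. So \eqref{one} and \eqref{f2} show that $Z:=T'f_0$ satisfies $\|Z-1\|_{c',s}\le C\delta$. For small $\theta$ we get $|Z^{-1}-1|\le\eps/3$ and $\|Z^{-1}-1\|_{c',s}\le C\delta$. Since $(1+\eps/3)^2\le1+\eps$, the operator
\[
T:=Z^{-1}\,T'\,G\,S
\]
is a strategy on $(s,\tau]$, and $T^\eta1=Z^{-1}T'^{\,\eta}f_\eta$.

\smallskip
{\em Step 4: $T$ is good.} If $m_*\ne0$, then \eqref{one}, \eqref{f1} and the goodness of $T'$ give
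\[
\|T^\eta1\|_{c',s}^{\tau,\eta}\le e^{-c_0}+Cp^{-1/5}+C\delta\le1-\gamma\le V_s(\eta).
\]
If $m_*=0$, then \eqref{one}, \eqref{f2} and \eqref{f3} give
\begin{equation}\label{main}
\|T^\eta1\|_{c',s}^{\tau,\eta}\le|\wh w(x)|M+Cp^{-1/5}v+C\delta,\qquad M:=\|T'^{\,\eta}1\|_{c',t}^{\tau,\eta}\le V_t(\eta).
\end{equation}
In both cases $\|T^\eta1\|_{c',s}\le2$. By Proposition \ref{props}(ii), it remains to treat $m_*=0$ with $v_\tau(\eta)>\beta$.

Let $M_0$ be the term $\zeta=0$ of $M$. A Fourier coefficient of $T'^{\,\eta}1$ has modulus at most $1$, so $M_0\le V_\tau(\eta)\le1-\gamma\beta$. Every other term gains a factor at most $e^{c'-c}$ when $c$ is replaced by $c'$. Hence
\[
M\le M_0+e^{c'-c}(1-M_0)\le1-\tfrac12\gamma\beta(c-c').
\]
As $V_s(\eta)\ge1-\gamma v$, this and \eqref{slack} give the two bounds
\[
|\wh w(x)|M\le V_s(\eta)+\gamma v-\tfrac12\gamma\beta(c-c'),\qquad|\wh w(x)|M\le V_s(\eta)-\tfrac12\gamma v .
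\]
Averaging them with weights $\frac16$ and $\frac56$,
\[
|\wh w(x)|M\le V_s(\eta)-\tfrac14\gamma v-\tfrac1{12}\gamma\beta(c-c').
\]
For large $p$ and small $\theta$, the last two terms absorb the errors in \eqref{main}.
\end{proof}

\section{Good strategies at all scales}\label{SCon}

With $H_1$ from Proposition \ref{regular} and $C_0$ from Lemma \ref{sep}, we fix $B=30C_0H_1$. Put $F_1=d_2=\Lambda^{B-2}$, $H_2=\Lambda$, and for $k\ge2$
\[
F_k=\exp(H_k^4),\qquad H_{k+1}=\exp(H_k^2),\qquad d_{k+1}=\exp(H_k^{3/2}).
\]
Recall that $\log q\le\Lambda^2$. For each $k\ge2$, Lemma \ref{sep} applies to $\Sigma(H_{k-1},F_{k-1})$ with $S=F_k^2$. It shows that any two points of this set are at distance at most $d_k$ or more than $F_k^2$. So the set falls into {\em clusters} of diameter at most $d_k$. The vector $(1,-1)$ shows that it contains $0$. We remove the cluster at $0$, and put
\[
\Sigma_k=\Sigma(H_{k-1},F_{k-1})\setminus[-d_k,d_k].
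\]
Thus $|b|>F_k^2$ for all $b\in\Sigma_k$.

A cut $t$ is {\em $1$-clean} if \eqref{clean1} has no solution with $H=H_1$ and $F=F_1$. It is {\em $k$-clean} if moreover $\Sigma_j\cap[t-10F_j,t]=\emptyset$ for $2\le j\le k$. Let $L_1=\Lambda^{B-1}$, and $L_k=40F_k$ for $k\ge2$. Every interval of length $L_k$ contains a $k$-clean cut. For $k=1$ this is Lemma \ref{calm}. For $k\ge2$ it follows by induction, since $\Sigma_k$ excludes at most one subinterval, of length at most $11F_k$.

Let $c_1=c_0/2$ and $c_k=c_{k-1}-c_0/(5k^2)$, so that $c_k\ge c_0/4$ for all $k$.

\begin{proposition}\label{induction}
Let $k\ge1$, and let $s,t$ be cuts with $t-s\ge\Lambda$ and $[s,t]\cap[-F_1,F_1]=\emptyset$. Suppose that $t$ is $1$-clean, that $\Sigma_{k+1}\cap[s,t]=\emptyset$, and that
\[
\Sigma_j\cap[s,t]\cap[t-10F_j,t]=\emptyset\qquad(2\le j\le k).
\]
Then there is a $c_k$-good strategy on $(s,t]$ that ends with a regular step.
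\end{proposition}

\begin{proof}
{\em The case $k=1$.} Divide $(s,t]$ by $1$-clean cuts into intervals $(s',t']$ with lengths between $\Lambda$ and $\Lambda^B$. Suppose that a non-zero $\zeta\in\Gamma_{t'}$ has $N_{s'}(\zeta)\le H_1$ and $|\bar\zeta|\le2e^{H_1-t'}$. As $t'$ is $1$-clean, $\|\zeta\|>e^{2F_1-t'}$. By \eqref{size}, the number $b=\max(s',-\log\|\zeta\|)$ satisfies $e^{-b}\le\|\zeta\|\le e^{H_1-b}$. So $s'\le b<t'-2F_1+H_1$, whence $|\bar\zeta|\le e^{-b-F_1}$ and $b\in\Sigma_2\cap[s,t]$. This is impossible. So each interval carries a regular step, and we compose these steps.

\smallskip
{\em The inductive step.} Let $k\ge2$. We argue by a second induction, on the number of clusters of $\Sigma_k$ that meet $[s,t]$. If there are none, the case $k-1$ applies. Otherwise take $b\in\Sigma_k\cap[s,t]$ in the lowest such cluster. Then $t>b+10F_k$.

Define $u$ by $e^u=p^{1/40}k^{10}$. Let $\ell=\Lambda$ if $e^u<p^{1/10}$, and $\ell=\exp(e^{2u})$ otherwise. In the second case $k\ge p^{3/400}$ and $\ell\le\exp(k^{27})$. Put $k'=\max(1,k-2)$. For $b'\in\Sigma_k\cup\Sigma_{k-1}$ with $s\le b'\le b$ (only $b'=b$ is needed when $k=2$), we choose an interval $J(b')=(s',t']$ as follows:
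\begin{itemize}
\item $t'$ is a $u$-quiet cut in $[b'+d_k+\ell,\ b'+d_k+2\ell]$, given by Lemma \ref{fourier}(c);
\item $s'$ is a $k'$-clean cut in $[b'-d_k-L_{k'}-\Lambda,\ b'-d_k-\Lambda]$, which we replace by $s$ if it is less than $s+\Lambda$.
\end{itemize}
Let $(s_1,t_1]=J(b)$. We next need a strategy on $(s,s_1]$, and a cluster of $\Sigma_{k-1}$ just below $s_1$ may be in the way.

If $s_1=s$ nothing is needed. If $k=2$, or if $\Sigma_{k-1}$ does not meet $[s,s_1]\cap[s_1-10F_{k-1},s_1]$, the case $k-1$ applies to $(s,s_1]$. Otherwise take $b'$ in this intersection and let $(s_2,t_2]=J(b')$. By the separation of the clusters of $\Sigma_{k-1}$, the case $k-1$ then applies to $(s,s_2]$, unless that interval is empty. If $t_2\le s_1-\Lambda$ it also applies to $(t_2,s_1]$, which misses $\Sigma_{k-1}$. If $t_2>s_1-\Lambda$ we merge the two intervals, that is, we replace $s_1$ by $s_2$ and discard $(s_2,t_2]$.

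We are left with one or two exceptional intervals $(s_i,t_i]$, and the rest of $(s,t_1]$ carries $c_{k-1}$-good strategies. The exceptional intervals have length at least $\max(\Lambda,u)$, and at most
\[
4d_k+2L_{k'}+4\ell+5\Lambda .
\]
This is at most $\Lambda^B$ if $k=2$. If $k\ge3$ it is at most $H_k^{1/2}$, by the growth of the sequence $H_k$, and $H_k\le F_{k-1}$. By Lemma \ref{fourier}, in Proposition \ref{steer} we may take $D=\log C_1$ if $k=2$, and $D=t_i-s_i\le H_k^{1/2}$ if $k\ge3$. We take $H=H_k$ and $c-c'=c_0/(10k^2)$. Since $e^{-u/2}=p^{-1/80}k^{-5}$, condition (ii) of that proposition holds for large $p$, uniformly in $k$.

Choose $(k-1)$-clean cuts
\[
\tau_1\in[t_1+2F_k,\ t_1+3F_k],\qquad\tau_2\in[t_1+4F_k,\ t_1+5F_k].
\]
As $[t_1,\tau_2]$ misses $\Sigma_k$, the case $k-1$ gives strategies on $(t_1,\tau_1]$ and on $(\tau_1,\tau_2]$.

We check condition (i) for $s_i<t_i<\tau_i$. If a vector $\zeta$ violated it, then by \eqref{size} the number $\max(s_i,-\log\|\zeta\|)$ would lie in $\Sigma(H_k,F_k)\cap[s_i,t_i]$. But $[s_i,t_i]\subset[s,t]$ misses $\Sigma_{k+1}$. It also misses $[-d_{k+1},d_{k+1}]$, because it lies within $F_k$ of $b$, while $|b|>F_k^2$ and $d_{k+1}\le F_k$.

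Proposition \ref{steer} now gives a strategy on $(s_1,\tau_1]$. If there is a second exceptional interval, we compose this strategy with those on $(t_2,s_1]$ and $(\tau_1,\tau_2]$, and apply Proposition \ref{steer} again to get one on $(s_2,\tau_2]$. The total loss in the exponent is at most $c_0/(5k^2)$. Composing with the strategy on the lowest part, we have a $c_k$-good strategy on $(s,\tau]$, where $\tau$ is $\tau_1$ or $\tau_2$. Finally $\tau\le b+6F_k<t-\Lambda$, and $[\tau,t]$ meets fewer clusters of $\Sigma_k$. The second induction completes the proof.
\end{proof}

Call a cut {\em clean} if it is $k$-clean for every $k$.

\begin{corollary}\label{all}
For large $|r|$, the interval $[r-80|r|^{1/2},r]$ contains a clean cut. If $t$ is clean, $s\le t-\Lambda$ is a cut, and $[s,t]\cap[-F_1,F_1]=\emptyset$, then there is a $\frac{c_0}4$-good strategy on $(s,t]$ that ends with a regular step.
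\end{corollary}

\begin{proof}
Let $k$ be the largest index with $F_k^2\le4|r|$, and take a $k$-clean cut in $[r-L_k,r]$. It is clean, because $\Sigma_j$ misses $[-F_j^2,F_j^2]$ for $j>k$. For the second statement, apply Proposition \ref{induction} with $k$ so large that $[s,t]\subset[-F_{k+1}^2,F_{k+1}^2]$.
\end{proof}

\section{A lower bound for the dimension of intersections}\label{SDim}

For large $p$ we have
\begin{equation}\label{alpha}
1-\alpha\ge\dim_HC_p+\dim_HC_q-1-4\eps/\log p .
\end{equation}
After replacing $\eps$ by $\eps/5$, it is enough to obtain the exponent $1-\alpha$ in Theorem \ref{TCantor}, and $1-\alpha-o(1)$ in Theorem \ref{TInt}.

\begin{proof}[Proof of Theorem \ref{TCantor}]
Let $x_p\in C_p$ and $x_q\in C_q$, and let $t_0$ be a large negative clean cut. For $g=p,q$ let $g^{-n}$ be the least power of $g$ that exceeds $e^{t_0}$. Form $x_g'$ by keeping the first $n$ digits of $x_g$ and adding $\kappa g^{-n}/2$. Then $|x_g'-x_g|\le qe^{t_0}$. Since $g^{-n}\ge p^{1/10}e^{t_0}$, every point within $3e^{t_0}$ of $x_g'$ lies in $[0,1)$ and has its first $n+1$ digits less than $\kappa g$. Its remaining digits are governed by the positions of time less than $t_0$.

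Let $z$ satisfy $|z-(x_p'-x_q')|<e^{t_0}$. By Corollary \ref{all} there are clean cuts $t_0>t_1>\cdots$, tending to $-\infty$ with $t_{i+1}/t_i\to1$, and strategies on the intervals $(t_{i+1},t_i]$. Play these strategies one after another, starting from $[x_p',\,x_p'-z]$, and let $\mu$ be the law of the total move $y$. By Proposition \ref{does}, almost surely $|y|\le2e^{t_0}$ and all the phases of $[x_p'+y,\,x_p'+y-z]$ of time less than $t_0$ lie in $(0,\kappa)$. Hence
\[
x_p'+y\in C_p\cap(C_q+z).
\]
The first $i$ strategies compose to a strategy on $(t_i,t_0]$, and the later moves total at most $2e^{t_i}$. By Proposition \ref{does}, every interval of length $e^{t_i}$ has $\mu$-measure at most $Ce^{(1-\alpha)(t_i-t_0)}$. As $t_{i+1}/t_i\to1$, the mass distribution principle gives $\dim_H(C_p\cap(C_q+z))\ge1-\alpha$.

Let $U$ be the union of all these open intervals of values of $z$. Letting $t_0\to-\infty$ shows that $x_p-x_q$ lies in the closure of $U$. The statement about $C_p+C_q$ follows because $C_q=\lambda_q-C_q$.
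\end{proof}

\section{Application: integers with small digits in two bases}\label{SApp}

Our strategies stop short of the lowest digits, because of the exact resonance $(1,-1)$. We show that they make these digits all zero with probability bounded below.

\begin{proof}[Proof of Theorem \ref{TInt}]
Fix a cut $s>F_1$. Let $p^a$ and $q^b$ be the largest powers of $p$ and $q$ below $e^s$, and let $Q=p^aq^b$. Let $\psi\ge0$ be smooth and $Q$-periodic, with mean $1$ and support in $(0,1)+Q\Z$. Write $\psi(x)=\sum_m\psi_me(mx/Q)$, so that $\psi_0=1$, $|\psi_m|\le1$ and $\sum|\psi_m|<\infty$.

For a large clean cut $t$, let $T_t$ be the strategy on $(s,t]$ from Corollary \ref{all}. Start it from $[x_0,x_0]$ with $x_0=2e^t$, and let $\nu_t$ be the law of $x=x_0+y$. Then
\begin{equation}\label{bottom}
\int\psi\,d\nu_t\ge1-\sum_{m\ne0}|\psi_m|\,\|T_t^{m/Q}1\|_\infty .
\end{equation}

Fix $m\ne0$. Since $p$ and $q$ are coprime, every $\zeta\in\Gamma$ with $\bar\zeta=-m/Q$ is a non-zero point of $\Gamma_s$. Let $r_m$ be the least value of $e^s\|\zeta\|$ among these vectors. Different $m$ give different vectors, so $\sum_{m\ne0}r_m^{-10}\le C/p$ by \eqref{lattice}.

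Fix also $H$. By \eqref{good} and \eqref{tail}, the Fourier coefficients of $T_t^{m/Q}1$ at vectors with $N_s(\zeta)>H$ or $|m/Q+\bar\zeta|>e^{H-t}$ have absolute sum at most $Ce^{-c_0H/4}$. The set $\{\zeta\in\Gamma:N_s(\zeta)\le H\}$ is compact in $\R^2$. So, as $t\to\infty$, all the other vectors come arbitrarily close to solutions in $\Gamma$ of $\bar\zeta=-m/Q$. For large $t$ they satisfy $1+e^s\|\zeta\|\ge r_m$, and by \eqref{good} their coefficients have absolute sum at most $2r_m^{-10}$. Letting $H\to\infty$ gives
\[
\limsup_{t\to\infty}\|T_t^{m/Q}1\|_\infty\le2r_m^{-10}.
\]
As $\|T_t^\eta1\|_\infty\le1$, dominated convergence shows that the right side of \eqref{bottom} is at least $1/2$ for all large clean $t$.

Thus, with $\nu_t$-probability at least $1/(2\|\psi\|_\infty)$, the integer $n=\lfloor x\rfloor$ is divisible by $Q$. All the digits of such an $n$ are small enough. Those governed by positions of time less than $s$ are zero. Those governed by positions in $(s,t]$ are covered by Proposition \ref{does}. For the positions $(g,a')$ above $t$ we have $0\le x/g^{a'}\le4p^{-1/10}<\kappa$.

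By the density bound in Proposition \ref{does}, there are at least $c\,e^{(1-\alpha)t}$ such integers in $[0,4e^t]$, with $c>0$ independent of $t$. By Corollary \ref{all} we can take $t=(1-o(1))\log X$ with $4e^t\le X$. The theorem now follows from \eqref{alpha}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{multi}]
By Kummer's theorem, a prime $g$ does not divide $(kn)!/(n!)^k$ if there are no carries when $k$ copies of $n$ are added in base $g$. This holds if all the base $g$ digits of $n$ are less than $g/k$. Apply Theorem \ref{TInt} with $\kappa=1/k$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{fourier}}

For $g=p,q$ and $k\in\Z$ put
\[
f_g(k)=|\wh\phi_g(k)|\,e^{c_0\sigma(k)}(1+p^{-1/10}|k|)^{10},\qquad\text{where }\ \wh\phi_g(k)=\wh\phi(k)\,\frac{\sin(\pi k/g)}{\pi k/g}.
\]
This vanishes at the non-zero multiples of $g$. By the choice of $c_0$ and the rapid decay of $\wh\phi$, for large $p$
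\begin{equation}\label{residue}
\sum_{k\equiv0\ (g)}f_g(k)=1,\qquad\sum_{k\equiv r\ (g)}f_g(k)\le e^{-c_0}\quad\text{if }r\not\equiv0\ (g).
\end{equation}
Also $f_g\le f$, where $f\le1$ is a rapidly decreasing function on $\Z$ that depends only on $\phi$. Expanding the product $\Psi$, and using $e^{s-t(j)}\le p^{-1/10}$ for $t(j)>s$, we get
\begin{equation}\label{expand}
|\wh\Psi(\zeta)|W_{c_0,s}(\zeta)\le\sum_k\prod_{j=(g,a)}f_g(k_j),
\end{equation}
where the sum is over the representations $\zeta=\sum k_j\xi_j$ by positions in $(s,t]$. We call the $k_j$ the entries of $k$.

\subsubsection*{Proof of (a)}
In each base, sum over the entries starting from the latest position. Given $\zeta$ and the entries already chosen, the next entry is determined modulo $g$. While the residue is $0$, only the entry $0$ contributes. So \eqref{residue} gives $\wh\Psi(0)=1$ and the bound $e^{-c_0}$ for $\zeta\ne0$. Finally,
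\[
\|\Psi\|_{c_0,s}\le\Big(\sum_kf(k)\Big)^{2+2(t-s)/\Lambda}\le e^{t-s}.
\]

\subsubsection*{Proof of (b)}
Since $\wh w$ decays rapidly, it is enough to prove that, uniformly in $\eta$,
\begin{equation}\label{coset}
\sum\Big\{\prod_jf(k_j):\ \Big|\eta+\sum_jk_je^{-t(j)}\Big|\le e^{-t}\Big\}\le C .
\end{equation}
Let $Y=p^{1/100}$. We first sum over vectors whose entries are all at most $Y$ in modulus, one group at a time in increasing order of time. Suppose that the earlier entries are given. Two possible choices on the current group $\mathcal G$ differ by a vector $m$ with entries at most $2Y$ and
\[
\Big|\sum_{j\in\mathcal G}m_je^{-t(j)}\Big|\le8Yp^{-1/10}\min_{j\in\mathcal G}e^{-t(j)} .
\]
If $\mathcal G$ is a single position then $m=0$. If $\mathcal G$ is a couple, any two such vectors $m$ have determinant at most $32Y^2p^{-1/10}<1$, hence $0$. So either the choice is unique, or the possible choices differ by multiples of one primitive vector, for which $\mathcal G$ is resonant. Let $h$ be the larger modulus of the entries of this vector. In the corresponding coordinate at most one choice has modulus less than $h/2$, so the choices have total weight at most $1+Ch^{-3}$.

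By Observation \ref{once}, each primitive vector occurs for at most one couple in $(s,t]$. So the sum is at most $\prod_{h\ge1}(1+Ch^{-3})^{8h}\le C$, a bound independent of $B$.

For general vectors, fix the entries that exceed $Y$ and absorb them into $\eta$. This multiplies the bound by at most $\exp\big(2\Lambda^B\sum_{|k|>Y}f(k)\big)$, which is at most $2$ for large $p$. This proves \eqref{coset}.

\subsubsection*{Proof of (c)}
If $e^u<p^{1/10}$, the sum in \eqref{quiet} is empty on $\Gamma_t$. Suppose that $e^u\ge p^{1/10}$. Let $P_g(k)$ be the sum of $\prod_if_g(k_i)$ over all finite representations $k=\sum_{i\ge0}k_ig^i$. As in (a), $P_g\le1$. The entries $k_0,\dots,k_{n-1}$ determine $k$ modulo $g^n$, so $\sum_{|k|<g^n/2}P_g(k)\le C^n$. For $k=(k_1,k_2)\in\Z^2$ write $|k|=\max(|k_1|,|k_2|)$. It follows that, for large $p$,
\[
\sum_{|k|\le R}P_p(k_1)P_q(k_2)\le CR^{1/10}\qquad(R\ge1).
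\]
Put $\lambda=p^{1/2}$, and for $\mu\in[\lambda,2\lambda]$ let
\[
\Phi(\mu)=\sum_{k\ne0}P_p(k_1)P_q(k_2)\,\frac{(\lambda|k|)^{1/2}}{(1+|\lambda k_1+\mu k_2|)^2}.
\]
The mean over $\mu$ of $(1+|\lambda k_1+\mu k_2|)^{-2}$ is at most $C/(\lambda|k|)$. So $\Phi(\mu_*)\le Cp^{-1/4}$ for some $\mu_*\in[\lambda,2\lambda]$.

Suppose that $t=(a+\frac12)\Lambda$ with $a\in\Z$, and that for some integer $a'$ the number $\mu=e^tq^{-a'}$ satisfies
\begin{equation}\label{target}
|\log(\mu/\mu_*)|\le\tfrac12e^{-u}.
\end{equation}
Then $t$ is a cut. For $\zeta=(k_1p^{-a},k_2q^{-a'})\in\Gamma_t$ we have $e^t\bar\zeta=\lambda k_1+\mu k_2$. If $e^t\|\zeta\|\le e^u$, this differs from $\lambda k_1+\mu_*k_2$ by at most $1$. By \eqref{expand}, the sum in \eqref{quiet} is at most $C\Phi(\mu_*)\le p^{-1/5}$. So $t$ is $u$-quiet.

It remains to solve \eqref{target}. By Dirichlet's theorem there are integers $a_0,a_0'$ with $1\le a_0\le3e^u\log q$ and $|a_0\log p-a_0'\log q|\le\frac12e^{-u}$. As $p^{a_0}$ and $q^{a_0'}$ are distinct integers, this difference is at least $\frac12p^{-a_0}$ in modulus. Moving along multiples of $a_0$, we find a solution of \eqref{target} among any $4a_0p^{a_0}\log q$ consecutive values of $a$. These correspond to an interval of times of length at most $\exp(Ce^u\Lambda^3)\le\exp(e^{2u})$. \qed

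\end{document}
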